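\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Entire minimizers for type II superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a coupling constant $\lambda>1$, we study the configurations on $\R^3$ which minimize the magnetic Ginzburg--Landau energy under compact perturbations. We show that if the energy grows at most linearly, then such a configuration is the vacuum or a single straight vortex line of degree one. No bound on the density at infinity is assumed. First, we construct a calibration from the radial vortex, which gives the sharp lower bound for the energy of planar slices. Secondly, we show that a minimizer has a unique axis at infinity. Finally, we compare it with a family of parallel vortex lines.
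\end{abstract}
\maketitle

\section{Introduction}
For a complex function $\phi$ and a real one-form $A$ on $\R^2$ or $\R^3$, set $U=(\phi,A)$, $D=d-iA$ and $F=dA$. The magnetic Ginzburg--Landau energy, or abelian Higgs energy, is
\[
\E(U,\Omega)=\int_\Omega e(U),\qquad e(U)=\frac12\Big(|D\phi|^2+|F|^2+\frac\lambda4(1-|\phi|^2)^2\Big).
\]
The range $\lambda>1$ describes type II superconductors. We call $U\in H^1_{loc}$ an \emph{entire minimizer} if no compactly supported perturbation lowers its energy.

On $\R^2$ there is a radially symmetric solution $V$ of degree one \cite{Plohr,BC}. We denote its energy by $E_1$. Extending $V$ constantly in the third direction and applying a rigid motion, we obtain a \emph{straight vortex line}, whose energy in a ball $B_R$ grows like $2E_1R$. The analogue of De Giorgi's problem asks whether these lines are the only nontrivial entire minimizers with linear energy growth.

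For the Allen--Cahn equation, the corresponding question was answered by Savin \cite{Savin}. For the Ginzburg--Landau energy on $\R^3$ without magnetic field, Sandier and Shafrir \cite{SS} showed that a minimizer with density less than that of one line is constant. The closest result to ours is due to De Philippis, Halavati and Pigati \cite{DHP}. For $\lambda=1$, they proved that an entire minimizer in any dimension is two-dimensional if its density is close to that of one vortex, and that in dimension at most four the same holds for all solutions.

In this paper we answer the question in $\R^3$ for every $\lambda>1$ and every density.
\\

$\bullet$ \textbf{Rigidity of Entire Minimizers.} Our main result is the following.

\begin{thm}\label{main}
Let $\lambda>1$. A configuration $U$ on $\R^3$ with
\begin{equation}\label{growth}
\liminf_{R\to\infty}R^{-1}\E(U,B_R)<\infty
\end{equation}
is an entire minimizer if and only if it is gauge equivalent to the vacuum $(1,0)$ or to a straight vortex line.
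\end{thm}

\begin{rem}
The theorem fails at $\lambda=1$. There, all the planar multivortices of Taubes \cite{JT} extend to entire minimizers on $\R^3$. For $\lambda>1$, the repulsion between $n$ parallel lines is exponentially small in their distance and disappears in the blow-down. To exclude $n\ge2$ we have to compute the energy of a large cylinder up to an error tending to zero.
\end{rem}

\begin{rem}
Some growth condition is needed. For a constant $b\geq\lambda/2$, the normal state $\phi=0$, $F=b\,dx^1\wedge dx^2$ is an entire minimizer with cubic growth. This follows from $\int|D\phi|^2\ge\int F_{12}|\phi|^2$ by completing the square.
\end{rem}

We expect that cubic growth is the only obstruction, but we do not prove this.

\begin{conj}
Theorem \ref{main} holds with \eqref{growth} replaced by $\E(U,B_R)=o(R^3)$.
\end{conj}

$\bullet$ \textbf{Energy of Planar Slices.} We call a configuration on $\R^2$ \emph{admissible} if it is smooth, has finite energy, and $|\phi|\to1$ at infinity. Its degree is the winding number of $\phi$ on a large circle. Our lower bounds come from the following inequality.

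\begin{thm}\label{planar}
Let $\lambda>1$ and let $U$ be admissible of degree $n$. Then $\E(U,\R^2)\ge|n|E_1$. If equality holds and $n\ne0$, then $|n|=1$ and $U$ is $V$ up to translation, gauge and complex conjugation.
\end{thm}

The planar minimization problem goes back to the conjectures of Jaffe and Taubes \cite{JT}. Gustafson and Sigal \cite{GS} determined which radial vortices are stable. Rivi\`ere \cite{Riviere} showed for large $\lambda$ that minimizers exist only when $|n|\le1$. Uniqueness and symmetry of degree one minimizers are the subject of the recent preprint \cite{One}. We need all degrees and all $\lambda>1$. We know of no published proof in this generality, so we give a complete one.

The proof uses a distance function for the metric $|\phi|^2|dx|^2$. It combines the inequality of Fiala \cite{Fiala} and Hartman \cite{Hartman} for parallel curves, integrated against a weight as in Colding and Minicozzi \cite{CM}, with a duality for Lipschitz functions in the spirit of Brezis, Coron and Lieb \cite{BCL}. The resulting sublevel sets play the role of the growing balls of Jerrard \cite{Jerrard} and Sandier \cite{Sandier}.
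\\

$\bullet$ \textbf{Uniqueness of the Axis.} Applying Theorem \ref{planar} on spheres, we show in Theorem \ref{axis} that $\E(U,B_R)=2nE_1R+O((\log R)^C)$ for an integer $n$. Moreover, all but $O((\log R)^C)$ of this energy lies near one fixed line. The error is small enough to start a hole-filling argument, which shows that $U$ is invariant along that line.
\\

\textbf{Structure of the article.} Section \ref{pre} contains the notations and some a priori estimates. In Section \ref{ode}, we construct the calibration. We prove Theorem \ref{planar} in Section \ref{plane}, find the axis in Section \ref{shape}, and prove Theorem \ref{main} in Section \ref{compare}.

\section{Preliminaries and notations}\label{pre}
Throughout, $\lambda>1$ is fixed. We say $U$ is \emph{vacuum} where $e(U)=0$. For a unit vector $X$, let
\[
e_X=\tfrac12\big(|D_X\phi|^2+|\iota_XF|^2\big).
\]
The restriction of $U$ to a surface with normal $X$ has energy density $e-e_X$. The \emph{vorticity} is the closed two-form $\omega$ given by
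\[
2\pi\omega=F+d\,\mathrm{Im}(\bar\phi D\phi)=(1-|\phi|^2)F+2\sum_{i<j}\mathrm{Im}(\overline{D_i\phi}D_j\phi)\,dx^i\wedge dx^j .
\]
It satisfies
\begin{equation}\label{omega}
|\omega|\le Ce,\qquad|\iota_X\omega|\le C\sqrt{e\,e_X}.
\end{equation}
The degree of an admissible configuration equals $\int_{\R^2}\omega$.

Let $\rho=|\phi|$. Where $\rho>0$, let $v=d\arg\phi-A$. Then $|D\phi|^2=|\nabla\rho|^2+\rho^2|v|^2$, $F=-dv$ and $2\pi\omega=d((\rho^2-1)v)$.

Suppose $0\le\chi\le1$, $|\nabla\chi|\le C$, and $\frac12\le\rho\le2$ wherever $\chi\neq1$. The \emph{cut-off} $U^\chi$ has the same phase as $U$, with $(\rho,v)$ replaced by $(1-\chi(1-\rho),\chi v)$. It equals $U$ where $\chi\equiv1$ and is vacuum where $\chi\equiv0$. From the formulas above,
\begin{equation}\label{cut}
e(U^\chi)\le Ce(U),\qquad\omega(U)-\omega(U^\chi)=d\alpha\quad\text{with }|\alpha|\le Ce(U).
\end{equation}
A planar configuration which is vacuum near the boundary of a disc will always be extended by the vacuum.

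Our competitors are built from pieces whose restrictions to the common faces are gauge equivalent. Such pieces glue to a section and a connection of a line bundle on $\R^3$. Every map $S^2\to S^1$ extends to the ball, so the result is a compact perturbation of $U$ in a suitable gauge. It has $\phi\in H^1_{loc}\cap L^\infty$ and $A,dA\in L^2_{loc}$, which is allowed by mollification.

An entire minimizer is smooth in a suitable gauge and solves the Euler--Lagrange equations \cite[Chapter V]{JT}. The next lemma is a variant of the maximum principle estimates in \cite[Chapter III]{JT}.

\begin{lem}\label{bounds}
If $U$ is an entire minimizer satisfying \eqref{growth}, then $|\phi|\le1$, and $F$, $D\phi$ and all their covariant derivatives are bounded on $\R^3$.
\end{lem}

\textit{Proof of Lemma \ref{bounds}.}
Let $w=\frac12(1-\rho^2)$. The equations and Kato's inequality give
\[
\Delta w=\lambda\rho^2w-|D\phi|^2,\qquad\Delta|F|\ge\rho^2|F|-|D\phi|^2 .
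\]
The first equation and the Keller--Osserman estimate give $w\ge0$. Next, $\Delta(|F|-w)\ge\rho^2(|F|-\lambda w)$, so $(|F|-w-\lambda/2)_+$ is subharmonic. By \eqref{growth}, its mean square on $B_R$ tends to zero along a sequence of radii. Hence it vanishes and $F$ is bounded. Elliptic estimates in Coulomb gauge on unit balls give the rest.
\qed\\

In particular, around a point where $\rho\le\frac12$ there is a definite amount of energy in the unit ball. The same holds for the unit disc of any plane or large sphere through the point.

We use the following notations.\\
(1) $C$ and $c$ are positive constants depending on $\lambda$ and on the minimizer $U$.\\
(2) $\mathcal L(R)$ is any quantity bounded by $(\log R)^C$ for large $R$.\\
(3) $\chi_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.\\
(4) $V_h$ is the cut-off of $V$ by $\chi_0(|y|-h)$. For large $h$, its energy is at most $E_1+Ce^{-ch}$.

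\section{Rewriting the vortex equations}\label{ode}
The radial vortex is the smooth solution $V=(u(r)e^{i\vartheta},(1-a(r))d\vartheta)$, where
\[
u''+\frac{u'}r-\frac{a^2u}{r^2}+\frac\lambda2u(1-u^2)=0,\qquad\Big(\frac{a'}r\Big)'=\frac{au^2}r .
\]
We use the following facts from \cite{Plohr,BC}, see also \cite{GS}. On $(0,\infty)$ we have $0<u,a<1$, $u'>0$ and $a'<0$. At the origin $u(0)=0$, $u'(0)>0$ and $a(0)=1$. The functions $1-u$, $a$ and their derivatives decay exponentially. Set
\[
p=u',\quad j=\frac{au}r,\quad k=\frac ur,\quad b=-\frac{a'}r,\quad z=u^2,\quad w=\frac{1-z}2,\quad\eps=\lambda-1 .
\]
Then
\begin{equation}\label{sys}
p'=\frac{j^2-kp}u-\lambda uw,\quad j'=\frac{j(p-k)}u-ub,\quad k'=\frac{k(p-k)}u,\quad b'=-uj,\quad w'=-up .
\end{equation}
Define
\[
P=j^2-p^2+\lambda w^2-b^2,\qquad\sigma=\frac Pk,\qquad\theta=\frac{2p-\sigma}{2j},\qquad\kappa=b+\frac{\theta z}2 .
\]
These are smooth even functions of $r$. Hence they are smooth functions of $t=\int_0^ru\in[0,\infty)$. We denote $d/dt=u^{-1}d/dr$ by a dot.

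\begin{prop}\label{calib}
(1) For $t>0$ we have $|\theta|<1$ and $-2\dot\kappa\ge\sigma>0$. Both $\sigma$ and $\dot\sigma$ decay exponentially.\\
(2) $E_1=2\pi\kappa(0)-\pi\int_0^\infty\sigma\,dt$.\\
(3) There is a continuous function $\gamma(t)\geq0$, positive for $t>0$, such that for all $Z\in\R$, $\Pi\in\R^2$ and unit vectors $\nu$,
\begin{multline*}
|\Pi|^2+\frac\lambda4(1-Z)^2-\Big(\kappa-\frac{\theta Z}2\Big)^2-\Big|\Big(\dot\kappa-\frac{\dot\theta Z}2\Big)\nu-\theta\Pi\Big|^2-\dot\sigma Z-\sigma\nu\cdot\Pi\\
\ge\gamma\big((Z-z)^2+|\Pi-p\nu|^2\big).
\end{multline*}
\end{prop}

\textit{Proof of Proposition \ref{calib}.}
Let
\[
X=j-p,\qquad Y=\lambda w-b,\qquad\Xi=j^2-p^2,\qquad S=2X(k+j)-zY .
\]
From \eqref{sys},
\begin{equation}\label{der}
X'=-\frac{k+j}uX+uY,\qquad Y'=u(X-\eps p),\qquad\Xi'=-\frac{2\Xi}r+2u(\lambda wp-bj),\qquad P'=-\frac{2\Xi}r .
\end{equation}
We need the following chain of inequalities, whose proof is given afterwards.

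\begin{lem}\label{chain}
On $(0,\infty)$ we have\\
(1) $p\le j<k$, $w\le b<j$ and $P>0$;\\
(2) $\Xi\le\eps zw$;\\
(3) $wj\le bp<\lambda wj$, so that $w/b$ is nonincreasing;\\
(4) $w(\lambda w+b)<p(p+j)$;\\
(5) $0\le S\le\eps z^2/2$.
\end{lem}

Step 1: We compute $\eta=-\dot\theta$. Let $T=\lambda w-\theta b$ and $q=2(k-j)/z>0$. Differentiating $\sigma u=rP$ gives $z\dot\sigma=\sigma(k-p)-2\Xi$. Differentiating $\sigma=2(p-\theta j)$ and comparing, we obtain $\dot\sigma=j\eta-T$. Therefore
\begin{align}
j\eta&=T+\frac{\sigma(k-p)-2\Xi}z\label{e0}\\
&=T+\frac{\sigma q}2-\frac{2(1+\theta)jX}z\label{e1}\\
&=\frac{1-\theta}2\big(\lambda w+b+q(j+p)\big)-\frac{(1+\theta)S}{2z}.\label{e2}
\end{align}
For \eqref{e2} we used $\sigma=2(1-\theta)j-2X$ and $S/z=qX+4jX/z-Y$.

Consider the ratios $\tau=p/j$, $\beta=b/j$ and $\xi=w/b$. By Lemma \ref{chain},
\begin{equation}\label{ratio}
0<\xi\le\tau\le1,\qquad0<\beta<1,\qquad\beta^2\xi(1+\lambda\xi)<\tau(1+\tau).
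\end{equation}
Since $0<\sigma<P/j$, we have $\theta<\tau$ and
\begin{equation}\label{theta}
2(1+\theta)>(1+\tau)^2-\beta^2(\lambda\xi^2-1)>1+\tau+\beta^2>2\beta .
\end{equation}
So $|\theta|<1$, and $T>\lambda w-\tau b>0$ by Lemma \ref{chain}(3). Since $\dot\kappa=-j+\theta p-\eta z/2$, equation \eqref{e1} gives
\[
-2\dot\kappa-\sigma=2(1+\theta)X+\eta z=\frac zj\Big(T+\frac{\sigma q}2\Big)>0 .
\]
The decay is clear from the formulas for $\sigma$ and $\dot\sigma$. This proves Part (1).

Integrating $(ab)'=-r(b^2+j^2)$ and $(r^2P)'=2r(\lambda w^2-b^2)$, we get
\[
\kappa(0)=b(0)=\int_0^\infty(b^2+j^2)r\,dr,\qquad\int_0^\infty(\lambda w^2-b^2)r\,dr=0 .
\]
As $\sigma\,dt=rP\,dr$ and $E_1=\pi\int_0^\infty(p^2+j^2+b^2+\lambda w^2)r\,dr$, Part (2) follows.

Step 2: We reduce Part (3) to one inequality. Substitute $Z=z+\zeta$ and $\Pi=p\nu+\delta$ in the left side. The constant term vanishes because $(\sigma u)'=p^2-j^2+\lambda w^2-b^2$. The linear terms vanish because $\sigma=2(p-\theta j)$ and $\dot\sigma=j\eta-T$. What remains is
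\[
(1-\theta^2)|\delta|^2+\theta\eta\,\zeta\,\delta\cdot\nu+\tfrac14(\lambda-\theta^2-\eta^2)\zeta^2 .
\]
This form is positive definite exactly when
\begin{equation}\label{goal}
\eta^2<(1-\theta^2)(\lambda-\theta^2).
\end{equation}
It suffices to prove \eqref{goal} for $r>0$.

Step 3: Suppose $\eta<0$. Then \eqref{e1} gives $|\eta|\le2(1+\theta)X/z$. From \eqref{e2} and Lemma \ref{chain}(5), we get $|\eta|\le\eps(1+\theta)z/(4j)$. Multiplying the two bounds and using $X/j=1-\tau<1-\theta$, we obtain $\eta^2\le\eps(1-\theta^2)$. This implies \eqref{goal}.

Step 4: Suppose $\eta\ge0$, and let $\mu=\sqrt\lambda$. We have two upper bounds. By \eqref{e2},
\begin{equation}\label{up1}
\eta\le(1-\theta)\Gamma,\qquad\text{where }2\Gamma=\beta(1+\lambda\xi)+q(1+\tau).
\end{equation}
If $\mu\xi\le1$, then $\sigma k=P\le\Xi$, and \eqref{e0} gives
\begin{equation}\label{up2}
\eta\le\beta(\lambda\xi-\theta).
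\end{equation}
To estimate $q$, note that $uq'=2b-q(k+p)$, with both sides vanishing at $r=0$. So $q(r)$ is at most the maximum of $2b/(k+p)\le2\beta/(1+\tau)$ on $[0,r]$. Using \eqref{ratio} and the monotonicity of $\xi$, we obtain
\begin{equation}\label{q}
\max\Big\{q,\frac{2\beta}{1+\tau}\Big\}\le\min\Big\{\frac2{1+\xi},\sqrt{\frac2{\xi(1+\lambda\xi)}}\Big\}.
\end{equation}
Observe that \eqref{goal} follows from $\eta<\mu(1-\theta^2)$, and hence also from $\Gamma<\mu(1+\theta)$. There are four cases.

(a) Suppose $\lambda\xi\le1$. By \eqref{up2} and \eqref{theta}, $\eta\le\beta(1-\theta)<1-\theta^2$.

(b) Suppose $\mu\xi\le1$ and $\theta\le2/(\mu+1)$. Then $\eta\le\beta(\mu-\theta)$. If $\theta\le0$, we use $\beta<1+\theta$ and $(1+\theta)(\mu-\theta)\le(1-\theta)(\mu+\theta)$. If $\theta>0$, we use $\beta<1$ and $\mu-\theta\le(1-\theta^2)(\mu+\theta)$, which holds since $\theta(\mu+\theta)\le2$. Either way \eqref{goal} follows.

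(c) Suppose $\mu\xi\le1<\lambda\xi$ and $\theta>2/(\mu+1)$. By \eqref{q}, $\Gamma\le\frac{1+\mu}2+\frac{2\mu^2}{1+\mu^2}$. Hence
\[
\mu(1+\theta)-\Gamma>(\mu-1)\Big(\frac12-\frac{2\mu}{(1+\mu)(1+\mu^2)}\Big)\ge0 .
\]

(d) Suppose $\mu\xi>1$. Let $x=1/(\lambda\xi)<\xi$ and $s=\sqrt{(1+x)/2}$, so that $x\le s\le1$. The square root in \eqref{q} equals $\mu x/s$. Therefore
\[
2\Gamma\le\mu(1+\tau)\Big(s+\frac xs\Big)\le\mu(1+\tau)(1+x).
\]
On the other hand, inserting the last inequality of \eqref{ratio} into \eqref{theta} gives
\[
2(1+\theta)>(1+\tau)\Big(1+\frac{\tau(1+\xi)}{\xi(1+\lambda\xi)}\Big)\ge(1+\tau)\Big(1+\frac{1+x}{1+\lambda\xi}\Big)=(1+\tau)(1+x).
\]
So $\Gamma<\mu(1+\theta)$, and \eqref{goal} holds in all cases.
\qed\\

\textit{Proof of Lemma \ref{chain}.}
We use the following principle twice. Suppose $g$ tends to zero at $0$ and at $\infty$, $g'$ is a positive multiple of $\Psi$, and $\Psi'<0$ wherever $g<0$. Then $g\ge0$. Indeed, on a component of $\{g<0\}$ the derivative $g'$ would have to change sign from negative to positive.

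(1) By \eqref{der}, the principle applies to $g=X\exp\int_1^r(k+j)/u$ with $\Psi=Y$. So $X\ge0$. Then $(b-w)'=-uX\le0$ and $(j^2-b^2)'=-2j^2(k-p)/u<0$, and both functions vanish at infinity. By \eqref{der}, $X$ cannot vanish on an interval, so $P=\int_r^\infty2\Xi/s\,ds>0$.

(2) Let $G=\eps zw-\Xi$ and $\varpi=p/k$. Then $\varpi'=-r(G/z+w)$ and
\[
(r^2G)'=rz\Psi,\qquad\Psi=\eps(2w-z\varpi)+2(ab-\varpi w).
\]
Differentiating once more,
\[
\Psi'=-2\eps up(1+\varpi)-\eps rzw-2r(b^2-w^2)+\frac{rG}z(\eps z+2w+2z).
\]
This is negative where $G<0$, so $G\ge0$.

(3) and (4). We compute
\begin{gather*}
(b\varpi-aw)'=-\frac{rbG}z\le0,\qquad(\lambda aw-b\varpi)'=-\eps rjp-\frac{rb\Xi}z<0,\\
\big(p(p+j)-w(\lambda w+b)\big)'=-\frac{jG+2p(j+p)(k-j)}u<0 .
\end{gather*}
All three functions vanish at infinity, which gives the inequalities. Finally $(w/b)'=u(wj-bp)/b^2\le0$.

(5) We have $S(0)=0$ and
\begin{equation}\label{S}
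S'+\frac{2k+X}uS=u\big(X(Y-2b-z)+\eps zp\big).
\end{equation}
By (3), $\eps p\ge Yp/w+X$. Substituting $zY=2X(k+j)-S$ and using (4), we find
\[
S'+\Big(\frac{2k+X}u+\frac{up}w\Big)S\ge uX\Big(Y-2b+\frac{2p(k+j)}w\Big)\ge uX(Y+2\lambda w).
\]
Where $S<0$ we have $Y>0$, and hence $S'>0$. So $S\ge0$.

Next, $Y\le\eps w$ by (1). By (2) and (4), $XY\le\eps^2zw^2/(j+p)\le\eps zp$. Now \eqref{S} gives $S'\le2\eps uzp=(\eps z^2/2)'$.
\qed

\section{Lower bound for the planar energy}\label{plane}
In this section we prove Theorem \ref{planar}, and then describe the configurations which nearly attain the bound.
\\

\textit{Proof of Theorem \ref{planar}.}
By conjugation we may assume $n\ge1$. Assume first that $U$ is vacuum outside a compact set and that the zeros of $\phi$ are nondegenerate. They form a finite set $\mathcal Z$, with indices $n_a=\pm1$ whose sum is $n$.

Let $m>0$ be a smooth function equal to $1$ outside a compact set, and let $\mathrm{dist}$ be the distance for $m^2|dx|^2$. For a $1$-Lipschitz function $f:\mathcal Z\to[0,\infty)$, define
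\[
d(x)=\min_{a\in\mathcal Z}\big(f(a)+\mathrm{dist}(x,a)\big).
\]
Then $d=f$ on $\mathcal Z$, and $\nabla d=m\nu$ almost everywhere for a unit vector field $\nu$. Each component of $\{d<t\}$ meets $\mathcal Z$. Let $N(t)$ be the number of these components, and let $n(t)=\sum_{f(a)<t}n_a$. The following two lemmas are proved below.

\begin{lem}\label{weights}
One can choose $f$ with $\min f=0$ such that $n(t)\ge\max\{n,N(t)\}$ for almost every $t>0$.
\end{lem}

\begin{lem}\label{GB}
We have $\displaystyle-2\pi\int_0^\infty\sigma N\,dt\le\int_{\R^2}\big(\dot\sigma(d)m^2+\sigma(d)\,\nu\cdot\nabla m\big)$.
\end{lem}

Step 1: The inequality. The form $v$ is integrable and $dv=2\pi\sum n_a\delta_a-F$. So for every locally Lipschitz function $H$,
\begin{equation}\label{dual}
2\pi\sum_an_aH(a)=\int HF-\int dH\wedge v .
\end{equation}
We take $H=\kappa(d)-\theta(d)\rho^2/2$. Then $\nabla H=m\ell\nu-\theta\rho\nabla\rho$, where $\ell=\dot\kappa(d)-\dot\theta(d)\rho^2/2$.

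For $m$ we take a smoothing of $\max\{\rho,\delta\}$, chosen so that $m=\rho$ where $\rho\geq2\delta$ and $|\nabla m|\le|\nabla\rho|$. As $\delta\to0$, we have $m\to\rho$ uniformly and $\nabla m-\nabla\rho\to0$ in $L^1$. By \eqref{dual} and the Cauchy--Schwarz inequality,
\[
4\pi\sum_an_a\kappa(f(a))\le\int\big(|F|^2+\rho^2|v|^2+H^2+|\ell\nu-\theta\nabla\rho|^2\big)+o(1).
\]
We add Lemma \ref{GB} and apply Proposition \ref{calib}(3) with $Z=\rho^2$ and $\Pi=\nabla\rho$. This gives
\begin{equation}\label{rem}
4\pi\sum_an_a\kappa(f(a))-2\pi\int_0^\infty\sigma N\,dt+\mathcal R\le2\E(U,\R^2)+o(1),
\end{equation}
where
\[
\mathcal R=\int\gamma(d)\big((\rho^2-z(d))^2+|\nabla\rho-p(d)\nu|^2\big)\ge0 .
\]
Now $\sum n_a\kappa(f(a))=n\kappa(0)-\int_0^\infty\dot\kappa\,(n(t)-n)\,dt$. By Lemma \ref{weights} and Proposition \ref{calib}(1),(2), the first two terms of \eqref{rem} add up to at least
\[
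4\pi n\kappa(0)+2\pi\int_0^\infty\sigma\,(n(t)-n-N(t))\,dt\ge2nE_1 .
\]
Hence $\E(U,\R^2)\ge nE_1$.

For a general admissible $U$, we cut off on larger and larger annuli and perturb $\phi$ inside a fixed disc to make the zeros nondegenerate. The approximations converge to $U$ in $C^1_{loc}$, and their energies converge by \eqref{cut}. This proves the inequality.

Step 2: The equality case. Suppose $\E(U,\R^2)=nE_1$. Along the approximations, with $\delta\to0$ fast enough, we have $\mathcal R\to0$. The functions $d$ are uniformly Lipschitz, and each vanishes somewhere in a fixed disc. So a subsequence converges locally uniformly. The limit is positive where $\rho>0$, because $d\ge\mathrm{dist}(\cdot,\mathcal Z)$.

Let $s$ be the radius $r$ corresponding to this limit under $t=\int_0^ru$. From $\mathcal R\to0$ we get $\rho=u(s)$, and $|\nabla\rho|=u'(s)$ where $s>0$. Thus $s$ is smooth with $|\nabla s|=1$ outside the compact set $\mathcal Z_0=\{\phi=0\}$, and vanishes on $\mathcal Z_0$. It follows that $s$ is the Euclidean distance to $\mathcal Z_0$.

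By Motzkin's theorem, a closed set whose distance function is differentiable on its complement is convex. Suppose $\mathcal Z_0$ contains more than one point. Take $x_1\in\mathcal Z_0$ and a farthest point $x_0\in\mathcal Z_0$ from it, and let $X$ be the unit vector from $x_1$ to $x_0$. By convexity $\partial_X\phi(x_0)=0$. But $|\phi(x_0+hX)|=u(h)$ for $h>0$, which contradicts $u'(0)>0$.

So after a translation $\rho=u(|x|)$. The only zero is nondegenerate, hence $n=1$. Applying \eqref{dual} with $H=b(|x|)$, we get $\int(|F|^2+\rho^2|v|^2)\ge\int(b^2+j^2)$, with equality only if $v=a\,d\vartheta$. Since $\E(U,\R^2)=E_1$, equality holds, and $U$ is gauge equivalent to $V$.
\qed\\

\textit{Proof of Lemma \ref{weights}.}
Minimize $\sum n_af(a)$ over the nonnegative $1$-Lipschitz functions on $\mathcal Z$. Since $n>0$, the minimizers form a nonempty compact set, and they have $\min f=0$. Choose one for which $\sum f(a)$ is largest. Let $t>0$ not be a value of $f$.

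Lowering $f$ by a small constant on $\{f>t\}$ preserves the constraints. Hence $\sum_{f(a)>t}n_a\le0$, that is, $n(t)\ge n$.

Let $\Omega$ be a component of $\{d<t\}$. If $a\in\Omega\cap\mathcal Z$ and $f(a)=f(a')+\mathrm{dist}(a,a')$, then a minimizing geodesic from $a'$ to $a$ lies in $\{d<t\}$, so $a'\in\Omega$. We may therefore raise $f$ by a small constant on $\Omega\cap\mathcal Z$. Minimality gives $\sum_{a\in\Omega}n_a\ge0$, and equality would contradict the choice of $f$. Summing over the components, $n(t)\ge N(t)$.
\qed\\

\textit{Proof of Lemma \ref{GB}.}
By Hessian comparison, $\nabla^2d\le h\,\mathrm{Id}$ in the sense of distributions, where $h=C(1+\sum_a|x-a|^{-1})$. The mollifications $d_\epsilon$ satisfy the same bound with a larger constant. Moreover, $\nabla^2d_\epsilon$ converges almost everywhere to the Alexandrov Hessian of $d$. Differentiating $|\nabla d|^2=m^2$ shows that this Hessian satisfies $\nabla^2d(\nu,\nu)=\nu\cdot\nabla m$.

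Call a component of $\{d_\epsilon<t\}$ \emph{essential} if it meets $\mathcal Z$, and let $N_\epsilon(t)$ be the number of these. If $t\notin f(\mathcal Z)$, then $N_\epsilon(t)\le N(t)$ for small $\epsilon$, by uniform convergence. Let $\mathcal G_\epsilon$ be the set of regular points $x$ of $d_\epsilon$ lying on the boundary of an essential component of $\{d_\epsilon<d_\epsilon(x)\}$. Let $\mathbf t$ be the unit tangent to the level curves.

For a regular value, the boundary of each component has total curvature at most $2\pi$. By Sard's theorem and the coarea formula,
\[
\int_{\mathcal G_\epsilon}\sigma(d_\epsilon)\nabla^2d_\epsilon(\mathbf t,\mathbf t)\le2\pi\int_0^\infty\sigma N_\epsilon\,dt .
\]

We claim that a point $x\notin\mathcal Z$ where $d$ is differentiable lies in $\mathcal G_\epsilon$ for small $\epsilon$. Follow a minimizing geodesic from $x$ to a point of $\mathcal Z$ realizing $d(x)$. By semiconcavity $\nabla d$ is continuous at $x$, so $d_\epsilon$ strictly decreases on a fixed initial piece of the geodesic. On the remaining piece $d_\epsilon<d_\epsilon(x)$ by uniform convergence. This proves the claim.

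Thus $Q_\epsilon=\Delta d_\epsilon-1_{\mathcal G_\epsilon}\nabla^2d_\epsilon(\mathbf t,\mathbf t)$ converges almost everywhere to $\nu\cdot\nabla m$, and $Q_\epsilon\le Ch$. Integrating by parts,
\[
-\int\dot\sigma(d_\epsilon)|\nabla d_\epsilon|^2=\int\sigma(d_\epsilon)\Delta d_\epsilon\le2\pi\int_0^\infty\sigma N_\epsilon\,dt+\int\sigma(d_\epsilon)Q_\epsilon .
\]
Since $\sigma$ and $\dot\sigma$ decay exponentially, Fatou's lemma finishes the proof.
\qed

\begin{cor}\label{split}
Let $U_l$ be admissible of degree $n\ge0$, with the bounds of Lemma \ref{bounds} holding uniformly in $l$. Suppose $\E(U_l,\R^2)\to nE_1$. Then along a subsequence there are points $y^1_l,\dots,y^n_l$ whose mutual distances tend to infinity, such that $U_l(\cdot+y_l^i)\to V$ in $C^\infty_{loc}$ up to gauge. For each large fixed $s$, outside $\bigcup_iB(y^i_l,s)$ we eventually have $|\phi_l|>\frac12$, and the energy there is at most $Ce^{-cs}+o(1)$.
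\end{cor}

\textit{Proof of Corollary \ref{split}.}
The set $\{|\phi_l|\le\frac12\}$ is covered by boundedly many unit discs. Along a subsequence, these form clusters of bounded diameter whose mutual distances tend to infinity. Centered at each cluster, $U_l$ converges up to gauge to an admissible $U^i$ which is not the vacuum. The degrees $n_i$ add up to $n$, and
\[
nE_1\le\sum|n_i|E_1\le\sum\E(U^i,\R^2)\le nE_1 .
\]
By Theorem \ref{planar}, each $U^i$ is a translate of $V$ up to gauge. These limits account for all the energy.
\qed

\section{Shape of a minimizer at infinity}\label{shape}
From now on, $U$ is an entire minimizer on $\R^3$ satisfying \eqref{growth}. Let $S_r=\partial B_r$. We write $x=(y,x_3)$, and denote by $e_r$ and $e_3$ the densities $e_X$ in the radial and vertical directions.

\begin{thm}\label{axis}
There is an integer $n\ge0$ such that the following hold after a rotation. Let $\mathbf n=(0,0,1)$ and $\mathcal K=\{|x|\ge2,\ |y|\le|x|^{1/2}(\log|x|)^{C}\}$, with $C$ large.\\
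(1) $|\E(U,B_R)-2nE_1R|\le\mathcal L(R)$.\\
(2) $\E(U,B_R\setminus\mathcal K)+\int_{B_R}e_3\le\mathcal L(R)$.\\
(3) $\int_{S_R}\psi(x/R)\,\omega\to n(\psi(\mathbf n)-\psi(-\mathbf n))$ for every Lipschitz function $\psi$ on $S^2$.
\end{thm}

\textit{Proof of Theorem \ref{axis}.}
Let $I(r)$ be the energy of the restriction of $U$ to $S_r$, and let $\Theta=\liminf_{r\to\infty}I(r)$. Then
\begin{equation}\label{polar}
\E(U,B_R)=\int_0^RI\,dr+\int_{B_R}e_r\ge(\Theta-o(1))R ,
\end{equation}
so $\Theta$ is finite. Call $r$ \emph{good} if $I(r)\le\Theta+E_1/2$.

Let $r$ be large and good. Then $\{\rho\le\frac12\}\cap S_r$ is covered by boundedly many geodesic discs $\mathbb D(p_i,h)$ of radius $h=(\log r)^2$. If two centers are closer than $h^3$, we delete one and replace $h$ by $2h^3$. After boundedly many steps, the centers are $h^3$ apart and $(\log r)^2\le h\le\mathcal L(r)$.

Let $n_i$ be the winding number of $\phi$ around $\mathbb D(p_i,h)$, and let $k(r)=\sum|n_i|$. Then $\sum n_i=0$. Cut off outside these discs and use \eqref{omega} and \eqref{cut}. This shows that the distribution $M_r(\psi)=\int_{S_r}\psi(x/r)\,\omega$ satisfies
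\begin{equation}\label{atoms}
\Big|M_r(\psi)-\sum n_i\psi(p_i/r)\Big|\le\mathrm{Lip}(\psi)\,\mathcal L(r)/r .
\end{equation}
We will prove the following two bounds later.

\begin{lem}\label{lower}
The energy of $U|_{S_r}$ in $\mathbb D(p_i,3h)$ is at least $E_1|n_i|-Cr^{-3/2}$.
\end{lem}

\begin{lem}\label{upper}
We have $\E(U,B_r)\le E_1k(r)r+\mathcal L(r)$. Moreover, fix $\delta>0$. If $n_i>0>n_{i'}$ and $x_0$ is a point with $\delta r\le|x_0|\le r/2$, then for large $r$,
\[
\E(U,B_r)\le E_1\big((k(r)-2)r+|p_i-x_0|+|p_{i'}-x_0|\big)+\mathcal L(r).
\]
\end{lem}

Step 1: The density is quantized. By \eqref{polar} and the two lemmas,
\[
\Theta-o(1)\le E_1k(r)\le I(r)+o(1)
\]
for good $r$. Taking a sequence with $I(r)\to\Theta$, we see that $\Theta=2nE_1$ for an integer $n$. It follows that $k(r)=2n$ for all large good $r$. By Lemma \ref{lower}, $I(r)\ge\Theta-Cr^{-3/2}$ for all large $r$, whether good or not.

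Given $R$, let $r\ge R$ be the first good radius. By Lemma \ref{upper},
\[
\E(U,B_R)\le\Theta r+\mathcal L(r)-(\Theta+E_1/2)(r-R)\le\Theta R+\mathcal L(R).
\]
Together with \eqref{polar}, this proves Part (1) and
\begin{equation}\label{excess}
\int_0^R|I-\Theta|\,dr+\int_{B_R}e_r\le\mathcal L(R).
\end{equation}

Step 2: The axis. Let $r\le r'\le2r$. By Stokes' theorem, \eqref{omega} and \eqref{excess},
\[
|M_{r'}(\psi)-M_r(\psi)|\le\frac{C\,\mathrm{Lip}(\psi)}r\int_{B_{2r}}\sqrt{e\,e_r}\le\mathrm{Lip}(\psi)\,r^{-1/2}\mathcal L(r).
\]
Summing over dyadic scales, $M_r$ converges to a limit $M_\infty$ at this rate.

Let $r$ be good and $n_i>0>n_{i'}$. For $x_0=(p_i+p_{i'})/4$, we have
\[
|p_i-x_0|^2=|p_{i'}-x_0|^2=r^2-3|x_0|^2 .
\]
So Lemma \ref{upper} and Part (1) force $|p_i+p_{i'}|=o(r)$. Thus all positive centers are close to one point of $S_r$, and all negative centers are close to its antipode. By \eqref{atoms}, after a rotation $M_\infty=n(\delta_{\mathbf n}-\delta_{-\mathbf n})$. This is Part (3).

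Testing with $\psi=\min\{|x\mp\mathbf n|,1\}$ and using the rate of convergence, we find that the centers with $n_i\ne0$ are within $r^{1/2}\mathcal L(r)$ of $\pm r\mathbf n$. Hence their discs $\mathbb D(p_i,3h)$ lie in $\mathcal K$.

Step 3: The energy away from the axis. For good $r$, the energy of $U|_{S_r}$ outside $\mathcal K$ is at most $I(r)-\Theta+Cr^{-3/2}$, by Lemma \ref{lower}. For the other radii, $I(r)\le C(I(r)-\Theta)$. So \eqref{excess} gives $\E(U,B_R\setminus\mathcal K)\le\mathcal L(R)$. Inside $\mathcal K$ we have $e_3\le2e_r+C|y|^2|x|^{-2}e$. By \eqref{excess} and Part (1), the integral of the right side over $B_R\cap\mathcal K$ is at most $\mathcal L(R)$. This proves Part (2).
\qed\\

\textit{Proof of Lemma \ref{lower}.}
Let $g(s)$ be the energy of $U|_{S_r}$ in $\mathbb D(p_i,3h)\setminus\mathbb D(p_i,s)$. By \eqref{cut}, cutting off between the radii $s$ and $s+1$ increases the energy in $\mathbb D(p_i,3h)$ by at most
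\[
C\big(g(s)-g(s+1)\big)-g(s).
\]
This is at most $r^{-2}$ for some integer $s\in[h,2h]$. Otherwise $g$ would decrease geometrically for about $h\geq(\log r)^2$ steps while staying above $r^{-2}/C$, which is impossible.

We transfer the cut-off configuration to the plane by normal coordinates. This changes its energy by a factor $1+O(h^2/r^2)$. Theorem \ref{planar} now gives the bound.
\qed\\

\textit{Proof of Lemma \ref{upper}.}
We construct a competitor in $B_r$. On $B_r\setminus B_{r-1}$, pull back $U|_{S_r}$ radially and cut it off, so that on $S_{r-1}$ it is vacuum outside the projections of the discs $\mathbb D(p_i,2h)$. This costs at most $C$.

For each $i$, take $|n_i|$ segments from the origin to $p_i$, oriented according to the sign of $n_i$. For the second bound, let one segment to $p_i$ and one segment to $p_{i'}$ start at $x_0$ instead. The number of segments is bounded by Lemma \ref{lower}.

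We translate the segments one after another, by at most $Ch$, so that their lines become $2h+2$ apart. This is possible because each earlier line excludes only translations in a slab of width $4h+4$. Around each line we place the straight tube with cross-section $V_h$. The tubes are disjoint.

Define the \emph{junctions} to be the sets $B(p_i,h^2)\cap B_{r-1}$, the ball $B(0,h^2)$, and, for the second bound, the ball $B(x_0,h^2)$. They are disjoint. Each tube meets $S_{r-1}$ at an angle bounded below, inside its own junction, and misses the other junctions on $S_{r-1}$. Outside the junctions we use the tubes along the segments, and the vacuum elsewhere. The energy of this part is at most $E_1+Ce^{-ch}$ times the total length.

On the boundary of each junction we now have data with bounded $\phi$, $D\phi$ and $F$, and with total vorticity zero. So the bundle there is trivial. After a uniformly bi-Lipschitz map, the junction is a ball of radius $h^2$. By Hodge theory, there is a gauge on its boundary with $\|A\|_{L^2}\le Ch^2\|F\|_{L^2}$. Pull back $\phi$ and $A$ radially, and multiply both by a cut-off function vanishing on the concentric ball of half the radius. This extension has energy at most $h^C\le\mathcal L(r)$.

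Both bounds follow from the minimality of $U$.
\qed

\section{Comparison to parallel vortices}\label{compare}
We keep the integer $n$ and the coordinates of Theorem \ref{axis}. The last ingredient is the following estimate for the vertical energy.

\begin{prop}\label{hole}
As $L\to\infty$,
\[
\int_{B_{L/2}}e_3\le CL^{-1/2}\int_{B_{2L}}|x|^{1/2}e_3+o(1).
\]
\end{prop}

We first deduce the main theorem.
\\

\textit{Proof of Theorem \ref{main}.}
The vacuum is clearly a minimizer. For a smooth compact perturbation of a straight vortex line, every slice orthogonal to the line is admissible of degree $\pm1$. So the line is a minimizer by Theorem \ref{planar}.

Conversely, let $U$ be a minimizer satisfying \eqref{growth}. For $0<\alpha<1$, set
\[
K_\alpha=\int_{\R^3}\max\{1,|x|\}^{-\alpha}e_3 ,
\]
which is finite by Theorem \ref{axis}(2). Multiply the inequality of Proposition \ref{hole} by $\alpha L^{-1-\alpha}$ and integrate over $L\ge1$. By Fubini's theorem,
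\[
2^{-\alpha}K_\alpha\le C\alpha K_\alpha+o(1)\qquad\text{as }\alpha\to0 .
\]
Hence $K_\alpha\to0$, and so $e_3\equiv0$.

In a gauge with $A_3=0$, the configuration $U$ is then independent of $x_3$. By Theorem \ref{axis}(1), its planar energy is $nE_1$. It is admissible by Lemma \ref{bounds}, and has degree $n$ by Theorem \ref{axis}(3). If $n=0$, it is the vacuum. Otherwise, Theorem \ref{planar} shows that $n=1$ and that $U$ is a straight vortex line.
\qed\\

\textit{Proof of Proposition \ref{hole}.}
It suffices to prove the estimate along a subsequence of any sequence $L\to\infty$, with $C$ independent of the sequence.

Step 1: We cut off on the side of a cylinder. By Theorem \ref{axis}(2), there is $L'\in[L,2L]$ such that $U$ has energy $o(1)$ in the unit neighborhood of
\[
\mathcal N=\{L'\le|y|\le L'+3,\ |x_3|\le L+1\}.
\]
In particular $\rho>\frac12$ on $\mathcal N$. Let $\tilde U=U^\chi$, where $\chi$ has bounded derivatives, equals $1$ outside $\mathcal N$, and vanishes on $\{L'+1\le|y|\le L'+2,\ |x_3|\le L\}$. By \eqref{cut}, no compact perturbation lowers the energy of $\tilde U$ by more than $o(1)$.

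For $|t|\le L$, let $\tilde U_t$ be the restriction of $\tilde U$ to $\{|y|\le L'+2,\ x_3=t\}$, extended by the vacuum. These slices are admissible, and they all have the same degree.

Step 2: We choose two slices. Let $\zeta(x)=\chi_0(2|y|/|x_3|-1)$. It equals $1$ for $|y|\le|x_3|/2$ and vanishes for $|y|\ge|x_3|$. By Theorem \ref{axis}(2), for most $t\in[L/2,L]$ the slice $\tilde U_t$ has energy $o(1)$ in $\{|y|\ge t/2\}$. For such $t$, its degree is $\int_{x_3=t}\zeta\omega+o(1)$. By Stokes' theorem, this integral differs from $\int_{S_{2L}\cap\{x_3>0\}}\zeta\omega$ by at most $\mathcal L(L)/L$. So the common degree is $n$, by Theorem \ref{axis}(3).

Every slice thus has energy at least $nE_1$. By Theorem \ref{axis}(1),(2), the integral of their energies over $|t|\le L$ is at most $2nE_1L+o(L)$. Hence there are $t_+\in[L/2,L]$ and $t_-\in[-L,-L/2]$ such that $\tilde U_{t_\pm}$ has energy $nE_1+o(1)$, of which $o(1)$ lies in $\{|y|\ge|t_\pm|/2\}$. Corollary \ref{split} gives vortex centers $y^1_\pm,\dots,y^n_\pm$ in these slices, with $|y^i_\pm|\le|t_\pm|/2$.

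Let $\mathcal C=\{|y|\le L'+2,\ t_-\le x_3\le t_+\}$. Applying Theorem \ref{planar} on each slice,
\begin{equation}\label{below}
\E(\tilde U,\mathcal C)\ge nE_1(t_+-t_-)+\int_{B_{L/2}}e_3 .
\end{equation}

Step 3: We estimate $\mathcal D=\sum_i(|y^i_+|+|y^i_-|)$. The function $\psi=|y|\zeta$ is Lipschitz. As in \eqref{atoms},
\[
\int_{x_3=t_\pm}\psi\omega=\sum_i|y^i_\pm|+O(1).
\]
Apply Stokes' theorem between $x_3=0$, where $\psi=0$, and $x_3=t_\pm$. In $d\psi\wedge\omega$, the horizontal derivatives of $\psi$ pair with the contraction of $\omega$ by the vertical vector. The vertical derivative of $\psi$ is supported outside $\mathcal K$, apart from a bounded set. By \eqref{omega} and Theorem \ref{axis}(2),
\[
\mathcal D\le C\int_{B_{2L}}\sqrt{e\,e_3}+\mathcal L(L).
\]
Since $\int_{B_{2L}}|x|^{-1/2}e\le CL^{1/2}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{spread}
\frac{\mathcal D^2}L\le CL^{-1/2}\int_{B_{2L}}|x|^{1/2}e_3+o(1).
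\end{equation}

Step 4: We construct a competitor in $\mathcal C$. Fix a small $\delta>0$ and a large $s$.

In the unit layer next to each end, extend the slice $\tilde U_{t_\pm}$ constantly. Cut it off so that on the inner face the cut-off function is $\sum_i\chi_0(|y-y^i_\pm|-s)$. By \eqref{cut} and Corollary \ref{split}, this layer has energy at most $nE_1+Ce^{-cs}+o(1)$.

Around each center, choose a gauge in which the slice converges to $V$ and has the same phase as $V$ for $s\le|y-y^i_\pm|\le s+2$. Then the cut-off slice converges to $V_s$ in $C^1$, and agrees with it near the boundary of the disc of radius $s+2$. In the next unit layer we interpolate linearly to $V_s$. The energy of this layer obeys the same bound.

It remains to join the two families of vortices over $[t_-+2,t_+-2]$. There is a unit vector $X\in\R^2$ with
\[
|(y^i_\pm-y^{i'}_\pm)\cdot X|\ge c\,|y^i_\pm-y^{i'}_\pm|
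\]
for all $i,i'$ and both signs, where $c$ depends only on $n$. Label each family in increasing order of its $X$-coordinate. Let $\bar y^i(t)$ be the affine path from $y^i_-$ to $y^i_+$. For large $L$, consecutive paths have $X$-coordinates at least $2s+3$ apart.

Let $\tau(t)$ be the distance from $t$ to the ends of the interval, and set
\[
g=(1+\tau)^{1/3}-1,\qquad y^i(t)=\bar y^i(t)+2i\delta g(t)X,\qquad h(t)=s+\delta g(t).
\]
The discs $B(y^i(t),h(t)+1)$ are disjoint and lie in $\{|y|<L\}$. On the $i$-th tube, take $V$ extended constantly in $t$, cut it off by $\chi_0(|y|-h(t))$, and pull it back by $(y,t)\mapsto(y-y^i(t),t)$. Use the vacuum elsewhere.

The energy of the $i$-th tube per unit height is at most $E_1+Ce^{-ch(t)}+C|\partial_ty^i|^2$. Moreover,
\[
\int|\partial_ty^i|^2\,dt\le\frac{C\mathcal D^2}L+C\delta^2,\qquad\int e^{-ch(t)}\,dt\le C(\delta)e^{-cs},
\]
uniformly in $L$. The competitor has the same boundary data as $\tilde U$ on $\partial\mathcal C$. By Step 1,
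\[
\E(\tilde U,\mathcal C)\le nE_1(t_+-t_-)+\frac{C\mathcal D^2}L+C\delta^2+C(\delta)e^{-cs}+o(1).
\]
Combine this with \eqref{below} and \eqref{spread}. Letting $L\to\infty$, then $s\to\infty$, and then $\delta\to0$, we obtain the proposition.
\qed

\end{document}
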